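\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{example}{Example}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sz}{\mathsf{s}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\sgn}{\operatorname{sgn}}
\allowdisplaybreaks

\title{Polynomial-Time Simulation of Gaussian Boson Sampling at Constant Transmission via Covariance Splitting}
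\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In Gaussian boson sampling, squeezed light crosses an $m$-mode interferometer and the photons in each output are counted. If each photon survives with a fixed probability $\eta$, polynomial-time classical samplers are known for Haar-random interferometers. For arbitrary interferometers, known samplers need $\eta\to0$ and allow at most order $m^{3/4}$ detected photons.

We prove that, when all inputs are squeezed, there is a constant $\eta_*>0$ such that for $\eta\le\eta_*$ and \emph{every} interferometer the counts can be sampled to total variation error $\eps$ in time $\poly(m/\eps)$. The number of detected photons is then linear in $m$. The algorithm maintains a classical Gaussian displacement on the modes that have clicked, given which the remaining hafnians have logarithmic treewidth. Its analysis rests on a new fact about matrices: a random principal submatrix of small constant density of any symmetric contraction is close in operator norm to a matrix of treewidth $O(\log m)$.
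\end{abstract}

\tableofcontents

\section{Introduction}

We study the photon counts $n=(n_1,\dots,n_m)\in\N^m$ of a centered Gaussian state of $m$ optical modes. Their law $P_\Sigma$ is determined by
\begin{equation}\label{eq:pgf}
\E\prod_{j=1}^m z_j^{n_j}=\det\big(I+2(I-Z)\Sigma\big)^{-1/2},\qquad Z=\operatorname{diag}(z_1,z_1,\dots,z_m,z_m).
\end{equation}
Here $\Sigma\in\R^{2m\times 2m}$ is the covariance of the real and imaginary parts of the mode amplitudes, minus its vacuum value $I/4$. In Gaussian boson sampling \cite{Ham17}, the state is produced by sending squeezed vacua through an interferometer. Without loss, sampling from $P_\Sigma$ is conjectured to be hard for classical computers, in particular when every input is squeezed \cite{Lun14,Gri22}. The evidence for hardness extends to logarithmically many lost photons \cite{GOJ25}. Actual devices lose at least a constant fraction of their photons, and the complexity of that regime has been a central question since \cite{AB16}.

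One line of work gives samplers for all interferometers. If $\Sigma\succeq0$, then $P_\Sigma$ is a Gaussian mixture of products of Poisson laws and is easy to sample \cite{RRC16}. Loss alone never makes $\Sigma$ positive semidefinite. With $N$ squeezed inputs, replacing the state by such a classical one is accurate up to order $\sqrt N$ detected photons \cite{Qi20}, and the analysis of tensor network methods in \cite{Oh24} reaches the same power of $N$. Lim \cite{Lim26a} proved that classical states cannot do better in the worst case. He also gave samplers that reach $N^{2/3}$ photons in general, and $m^{3/4}$ photons when all $m$ inputs are equally squeezed. He asked whether these exponents are the true limit of polynomial-time simulation. All of these results require the transmission to vanish.

A second line of work treats constant transmission for special interferometers. Polynomial-time samplers exist at any fixed loss rate if the interferometer is Haar random \cite{GJ26,Lim26b,AM26}, and at high loss if it has constant depth \cite{Oh25}. The paper \cite{AM26} also gives a quasipolynomial-time sampler when the lossless output has polynomial $\chi^2$ divergence from a thermal law, a condition that already fails for a single layer of beam splitters. Whether structured interferometers keep the problem hard at fixed transmission is left open in \cite{Lim26b}.

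We show that below a constant transmission they do not. If all inputs have squeezing in a fixed interval $[r_0,r_1]\subset(0,\infty)$, there is $\eta_*>0$ such that, for every interferometer and every transmission $\eta\le\eta_*$, the counts can be sampled to error $\eps$ in time $\poly(m/\eps)$ (Theorem \ref{thm:gbs}). This raises the worst-case simulable photon number from $m^{3/4}$ to $\Theta(m)$, and it does so at inverse-polynomial error. Unequal squeezing and path-dependent loss are allowed. Vacuum inputs are allowed in the presence of thermal noise or dark counts at any fixed positive multiple of $\eta$. We do not cover vacuum inputs under pure loss. The threshold $\eta_*$ produced by the proof is very small, so the result concerns asymptotic complexity and not existing experiments.

The algorithm splits a covariance matrix into a positive definite part, realized by an auxiliary Gaussian vector, and a remainder that is handled exactly. Splittings of this type, with a multiple of the identity moved from one part to the other, have been used for spin systems \cite{BB19}, permanents \cite{Bar20} and posterior sampling \cite{MW24}. Auxiliary Gaussian displacements appear in the optical samplers of \cite{Bul22,Oh24}. In our case no useful splitting of $\Sigma$ itself is available. We split only the submatrix indexed by the modes that have clicked, and we update the splitting as the sample is generated. The main work is to show that this submatrix is always close to a matrix of logarithmic treewidth (Theorem \ref{thm:dec}). This extends to arbitrary contractions the random paving theorem of Bourgain and Tzafriri \cite{BT91,Tro08}, which assumes that all entries are polylogarithmically small.

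Section \ref{sec:prelim} collects facts about Gaussian states and states the problem. Section \ref{sec:alg} contains the algorithm and the theorems. The matrix results are proved in the two appendices.

\subsection{Notations}

We write $[m]=\{1,\dots,m\}$, $\N=\{0,1,\dots\}$ and $n(K)=\sum_{j\in K}n_j$. The symbol $\|\cdot\|$ is the Euclidean or operator norm. Matrices on $\R^{2m}$ are indexed by modes, so that $M_{uv}$ is a $2\times2$ block. We write $M_{XY}$ for a submatrix and $M_S=M_{SS}$. Let $\Omega$ be multiplication by $i$ on $\R^{2m}=\mathbb{C}^m$, and put $M^\natural=(M+\Omega M\Omega^{\top})/2$. For a graph $\Gamma$ on $S$, the matrix $M\circ\Gamma$ is obtained from $M_S$ by erasing the off-diagonal blocks that are not edges. We say that $M$ is \emph{supported on} $\Gamma$ if $M=M\circ\Gamma$. The \emph{$n$-width} of a tree decomposition is the maximum of $n(K)$ over its bags $K$. The density of the centered Gaussian law with covariance $G\succ0$ is $\phi_G$. Running times count operations on real numbers, with elementary functions and uniform or normal random variables at unit cost.

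\section{Preliminaries}\label{sec:prelim}

\subsection{Gaussian states and loop hafnians}

Let $B=B_+-B_-$ be a real symmetric matrix on $\R^{2S}$, written in terms of its positive and negative parts. Let $\alpha=g+B_+^{1/2}\zeta+iB_-^{1/2}\zeta'$, where $\zeta,\zeta'$ are independent standard normal vectors. For $n\in\N^S$ define
\[
h(B,g;n)=\E\prod_{j\in S}\frac{q(\alpha_j)^{n_j}}{n_j!},\qquad q(\alpha_j)=\alpha_{j,1}^2+\alpha_{j,2}^2 .
\]
By Wick's formula, $h$ is a loop hafnian divided by $\prod_j n_j!$. It is a polynomial in $(B,g)$, and modes with $n_j=0$ can be dropped. Any complex Gaussian vector with mean $g$ and $\E(\alpha-g)(\alpha-g)^\top=B$ gives the same value. In particular,
\begin{equation}\label{eq:conv}
h(B,g;n)=\int h(B-G,g+g';n)\,\phi_G(g')\,dg'\qquad\text{for all }G\succ0 ,
\end{equation}
and the analogous formula holds when $G$ acts on a subset of the modes.

\begin{lemma}\label{lem:haf}
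\begin{enumerate}[(a)]
\item If $B^\natural\succeq0$ and $g$ is real, then $h(B,g;n)\ge0$.
\item Let $B=B_0+L$, where $\operatorname{rank}L\le8$ and $B_0$ is supported on a graph with a given tree decomposition of $n$-width at most $k$. Then $h(B,g;n)$ can be computed in time $2^{O(k)}\poly(m)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For $g=0$ this is in \cite{BFI18}. Averaging over a real Gaussian vector of covariance $B^\natural$ reduces the claim to the case $B^\natural=0$. Write $q(\alpha_j)=\alpha_j^+\alpha_j^-$ with $\alpha_j^\pm=\alpha_{j,1}\pm i\alpha_{j,2}$. When $B^\natural=0$, all Wick pairings between $\alpha^+$ and $\alpha^-$ vanish. The means and pairings of $\alpha^-$ are the conjugates of those of $\alpha^+$. Hence $h=|\E\prod_j(\alpha_j^+)^{n_j}|^2/\prod_jn_j!$.

(b) If $L=0$, then $h$ is a loop hafnian on a graph of treewidth at most $2k$. Loop hafnians of complex matrices can be computed in time polynomial in the size and exponential in the width of a tree decomposition \cite[Lemma 1]{OLFJ22}. In general, write $L=\sum_{a\le8}u_au_a^\top$ with each $u_a$ real or imaginary. Then $h(B,g;n)=\E\,h(B_0,g+\sum_a\zeta_au_a;n)$. This is the Gaussian average of a polynomial of degree at most $2km$ in eight variables, and is found by interpolation.
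\end{proof}

For $j\in[m]$ let $A^j=\Sigma_{[j]}(I+2\Sigma_{[j]})^{-1}$ and $c_j=\det(I+2\Sigma_{[j]})^{-1/2}$, with $c_0=1$.

\begin{lemma}\label{lem:counts}
Assume $\|\Sigma\|\le\rho\le1/200$.
\begin{enumerate}[(a)]
\item The marginal probability of $(n_1,\dots,n_j)$ is $c_j\,h(A^j,0;(n_1,\dots,n_j))$. Moreover $\|A^j-\Sigma_{[j]}\|\le3\rho^2$, and $A^{j-1}-A^j_{[j-1]}$ has rank at most $2$.
\item If $S\subset[j-1]$, $n\in\N^S$, and $G$ is a symmetric matrix on $\R^{2S}$ with $\|G\|\le\rho$, then
\[
c_j\sum_{k\ge0}h\big(A^j_{S\cup\{j\}}-G\oplus0,\,(g,0);\,(n,k)\big)=c_{j-1}\,h(A^{j-1}_S-G,g;n).
\]
\item For all $K\subset[m]$ and $k\in\N$, we have $P_\Sigma(n(K)\ge k)\le2^{|K|}(4\rho)^k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Setting $z_u=1$ for $u>j$ turns \eqref{eq:pgf} into $c_j\det(I-2ZA^j)^{-1/2}$. This equals $c_j\E\exp(\sum_uz_uq(\alpha_u))$ with $B=A^j$ and $g=0$, which gives the marginal. Also $\Sigma_{[j]}-A^j=2\Sigma_{[j]}^2(I+2\Sigma_{[j]})^{-1}$. Since $I-2A^j=(I+2\Sigma_{[j]})^{-1}$, the Schur complement formula gives
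\[
A^{j-1}=A^j_{[j-1]}+2A^j_{[j-1],j}(I-2A^j_{jj})^{-1}A^j_{j,[j-1]},\qquad c_{j-1}=c_j\det(I-2A_{jj}^j)^{-1/2}.
\]
This proves (a). In (b), the sum over $k$ inserts the factor $e^{q(\alpha_j)}$, and it converges absolutely because the matrix has norm less than $1/2$. As $\alpha_j$ is centered, completing the square leaves the mean unchanged. It produces the determinant and the covariance correction in the last display. For (c), the function $\E z^{n(K)}=\det(I-2(z-1)\Sigma_K)^{-1/2}$ is analytic on $|z|\le1/(4\rho)$ and is at most $2^{|K|}$ at $z=1/(4\rho)$. Apply Markov's inequality.
\end{proof}

\subsection{The sampling problem and its difficulty}

We will sample from $P_\Sigma$ under the assumption
\begin{equation}\label{eq:ass}
\|\Sigma\|\le\rho,\qquad \Sigma^\natural\succeq\delta\rho\,I,
\end{equation}
where $\delta\in(0,1]$ is arbitrary and $\rho$ is a small constant depending on $\delta$. The second condition says that every normalized linear combination of modes has mean photon number at least $2\delta\rho$.

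\begin{example}[Squeezed inputs with loss]\label{ex:loss}
A squeezed vacuum with parameter $r$ has a matrix $\Sigma$ with eigenvalues $(e^{\pm2r}-1)/4$, so $\Sigma^\natural=\frac12\sinh^2(r)I$. A lossy interferometer is described by a complex $m\times m$ contraction $T$. Viewing $T$ as a real matrix that commutes with $\Omega$, it maps $\Sigma$ to $T\Sigma T^\top$. Uniform transmission $\eta$ corresponds to $T=\sqrt\eta\,U$ with $U$ unitary. Suppose that all inputs have squeezing in $[r_0,r_1]$ and that $b\eta I\preceq TT^\top\preceq\eta I$. Then \eqref{eq:ass} holds with $\rho=\eta e^{2r_1}/4$ and $\delta=2be^{-2r_1}\sinh^2r_0$.
\end{example}

\begin{example}[Vacuum inputs with noise]\label{ex:noise}
Let the squeezing lie in $[0,r_1]$ and let $\|T\|^2\le\eta\le1/2$. Thermal noise of $\bar n$ photons per output adds $\bar nI/2$ to $\Sigma$. If $b\eta\le\bar n\le\eta$, then \eqref{eq:ass} holds with $\rho=O(\eta)$ and with $\delta$ depending only on $(b,r_1)$. The same is true for threshold detectors with dark-count probability $p\in[b\eta,\eta]$. Indeed, by \eqref{eq:pgf}, every set of such detectors stays silent with the same probability as ideal threshold detectors applied to $(\Sigma+pI/2)/(1-p)$.
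\end{example}

In Example \ref{ex:loss}, half of the eigenvalues of $\Sigma$ are negative and of order $\rho$. The state is therefore far from classical. The chain rule does not help directly either, since Lemma \ref{lem:counts}(a) involves dense hafnians of order $\Theta(m)$. What we can use is that the set of clicked modes has low density. If $\Sigma$ had only tiny off-diagonal entries, random paving would suggest that its restriction to that set is nearly diagonal. For a general interferometer, the clicked set contains a positive density of strongly coupled groups, which may overlap and may have many different sizes. Polynomial running time requires a bound of $O(\log m)$, and not merely $\poly(\log m)$, on the part that is treated exactly.

\section{Sampling based on covariance splitting}\label{sec:alg}

Throughout this section \eqref{eq:ass} is in force, and $f=\delta\rho$.

\subsection{Covariance splitting}

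Let $A$ be a symmetric matrix on $\R^{2S}$ with $A^\natural\succeq\frac34fI$, and let $n\in\N^S$ satisfy $h(A,0;n)>0$. For $0\prec G\preceq\frac34fI$, Lemma \ref{lem:haf}(a) and \eqref{eq:conv} show that
\[
\mu_{A,G,n}(dg)=\frac{h(A-G,g;n)}{h(A,0;n)}\,\phi_G(g)\,dg
\]
is a probability measure. We call $G$ \emph{balanced} if $\|G-\frac f2I\|\le f/28$. The next lemma changes the splitting without ever computing the normalization $h(A,0;n)$.

\begin{lemma}[Change of splitting]\label{lem:change}
Let $G_0,G_1$ be balanced. Suppose that $A-G_0$ and $A-G_1-L$ are supported on one graph with a given tree decomposition of $n$-width at most $k$, where $L$ is a given symmetric matrix of rank at most $2$. Then a sample from $\mu_{A,G_0,n}$ can be turned into a sample from $\mu_{A,G_1,n}$ in expected time $2^{O(k)}\poly(m)$.
\end{lemma}

\begin{proof}
Go through the pairs $u\le v$ of $S$ in lexicographic order. At each pair, replace the blocks $(u,v)$ and $(v,u)$ of the current matrix by those of $G_1$. At any time, the untreated positions form at most three disjoint rectangles. Every intermediate $G$ therefore satisfies $\|G-G_1\|\le3\|G_0-G_1\|$, so $\|G-\frac f2I\|\le f/4$. For the same reason, $A-G$ is supported on the graph up to a term of rank at most $8$.

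Let $X=\{u,v\}$ and $Y=S\setminus X$. Under $\phi_G$, the conditional law of $g_X$ given $g_Y$ has mean $G_{XY}G_Y^{-1}g_Y$ and covariance $G'=G_X-G_{XY}G_Y^{-1}G_{YX}$. By \eqref{eq:conv},
\[
\int\phi_G(g)\,h(A-G,g;n)\,dg_X=\phi_{G_Y}(g_Y)\,h\big(A-G+G'\oplus0,\ (G_{XY}G_Y^{-1}g_Y,\,g_Y);\,n\big).
\]
The right side does not depend on $G_X$. So the replacement does not change the law of $g_Y$, and it suffices to redraw $g_X$ from its new conditional law.

After an affine change of variables, that law has density proportional to $p(x)\phi_I(x)$ in at most four dimensions. Here $p\ge0$ is a polynomial of degree $d\le4k$, which we obtain from Lemma \ref{lem:haf}(b) by interpolation. Gaussian hypercontractivity gives $\|p\|_2\le3^d\|p\|_1$, with norms taken under $\phi_I$. Mehler's formula gives $\sum_a2^{-a}\mathrm{He}_a(x)^2/a!=\sqrt{4/3}\,e^{x^2/3}$ for $x\in\R$. Expanding $p$ in Hermite polynomials and using Cauchy--Schwarz, we get
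\begin{equation}\label{eq:rej}
p(x)\le\tfrac43(3\sqrt2)^d\,e^{\|x\|^2/6}\,\|p\|_1 .
\end{equation}
Rejection sampling from $\phi_{3I/2}$ thus succeeds after $2^{O(k)}$ trials on average.
\end{proof}

\subsection{Sparse approximation of the clicked submatrix}

We need a balanced $G$ for which $A-G$ has small treewidth. The starting point is that every principal submatrix with a large eigenvalue contains a witness that can be specified with a constant number of bits per element.

\begin{lemma}[Witnesses]\label{lem:wit}
For every $\gamma\in(0,1)$ there are $c>0$ and a randomized procedure $\mathsf{Guess}$ with the following property. The procedure takes a symmetric $H\in\R^{N\times N}$ with $\|H\|\le1$ and an index $i$, and returns a subset of $[N]$ in expected polynomial time. Every $T\subset[N]$ with $\lambda_{\max}(H_T)\ge\gamma$ contains a set $F$ such that $\|H_F\|\ge\gamma/6$ and
\[
\P\big(\mathsf{Guess}(H,i)=F\big)\ge c^{|F|}\qquad\text{for all }i\in F .
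\]
\end{lemma}

The proof is in Appendix \ref{app:wit}. The procedure does not know $T$. Hence at most $c^{-k}$ witnesses of size $k$ contain a given index, and a random set of small constant density is unlikely to contain any witness with more than $O(\log N)$ elements. Overlapping witnesses can still form large connected clusters. This is why the next theorem bounds a treewidth and not a block size.

\begin{theorem}\label{thm:dec}
For every $\gamma\in(0,1)$ there are constants $D$ and $t_{\min}\ge2$ such that the following holds. Let $E$ be a symmetric matrix on $\R^{2m}$ with $\|E\|\le1$, let $t\ge t_{\min}$ be an integer, and let $\eps\in(0,1)$. With probability at least $1-\eps$, a preprocessing step of expected cost $\poly(m,D^t,\log(1/\eps))$ determines a graph $\Gamma(S)$ on each $S\subset[m]$ and a family $\cK$ of subsets of $[m]$ as follows.

The family $\cK$ contains all singletons and has at most $mD^{\max(k,t)}$ members of size $k$. Call $n\in\N^m$ \emph{good} if $n(K)\le t$ for every $K\in\cK$ with $K\subset\supp n$. If $n$ is good and $S_j=[j]\cap\supp n$, then for every $j$:
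\begin{enumerate}[(a)]
\item $\|E_{S_j}-E\circ\Gamma(S_j)\|\le\gamma$;
\item $\Gamma(S_{j-1})\cup\Gamma(S_j)$ has a tree decomposition of $n$-width at most $4t$.
\end{enumerate}
These graphs and decompositions can be computed from $(S_{j-1},S_j)$ in time $\poly(m,D^t)$.
\end{theorem}

The proof is in Appendix \ref{app:dec}.

\begin{remark}
Let $S$ contain each index independently with probability at most $1/(4D)$, and take $n=\mathbf 1_S$ and $t=\max(t_{\min},\lceil2\log_2m\rceil)$. A union bound shows that, with probability at least $1-1/m$, the matrix $E_S$ is within $\gamma$ of a matrix of treewidth $O(\log m)$. The order $\log m$ is optimal, as one sees from block-diagonal matrices with constant blocks of size $c\log m$.
\end{remark}

\subsection{Mode-by-mode sampling algorithm}

Apply Theorem \ref{thm:dec} with $E=\Sigma/\rho$, $\gamma=\delta/50$, $t=\max(t_{\min},\lceil\log_2(4m/\eps)\rceil)$ and failure probability $\eps/4$. For $S\subset[j]$ define
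\[
B(S)=\Sigma\circ\Gamma(S)-\tfrac f2I,\qquad G(S,j)=A^j_S-B(S).
\]
The algorithm stores the counts $n$ drawn so far, their support $S$, and a vector $g\in\R^{2S}$. All three are initially empty. For $j=1,\dots,m$ it performs the following steps.
\begin{enumerate}
\item Use Lemma \ref{lem:change} with $A=A^{j-1}_S$ to pass from $G(S,j-1)$ to $G=G(S,j)$.
\item Draw $n_j$, choosing the value $k\in\{0,\dots,t\}$ with probability
\[
\frac{c_j\,h\big(A^j_{S\cup\{j\}}-G\oplus0,\,(g,0);\,(n,k)\big)}{c_{j-1}\,h(A_S^{j-1}-G,g;n)} .
\]
Stop with the remaining probability.
\item If $n_j\ge1$, put $A=A^j_{S\cup\{j\}}$ and $G_0=G\oplus\frac f2I_2$. Draw $g_j$ from its conditional law given $g$ under $\mu_{A,G_0,(n,n_j)}$. Add $j$ to $S$, and use Lemma \ref{lem:change} to pass from $G_0$ to $G(S,j)$.
\end{enumerate}
The output is $n$. If the algorithm stops, meets an undefined operation, or exceeds a polynomial time limit fixed below, it outputs $0$.

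\begin{theorem}\label{thm:main}
For every $\delta\in(0,1]$ there is $\rho_*>0$ such that the following holds. If $\Sigma$ satisfies \eqref{eq:ass} with $\rho\le\rho_*$, the algorithm runs in time $\poly(m/\eps)$, and its output is within total variation distance $\eps$ of $P_\Sigma$.
\end{theorem}

\begin{proof}
Take $\rho_*=\min(\delta/200,1/(32D))$, and condition on successful preprocessing. If $K\subset\supp n$ and $n(K)>t$, then $n(K)\ge\max(|K|,t)$. Lemma \ref{lem:counts}(c) therefore gives
\[
P_\Sigma(n\text{ is not good})\le\sum_{k\ge1}m(8D\rho)^{\max(k,t)}\le m(t+1)4^{-t}\le\eps/4 .
\]
Call a prefix good if it is good when padded with zeros. Prefixes of good vectors are good.

We have $3\rho^2\le0.015f$, so $(A^j)^\natural\succeq\frac34fI$ for all $j$. If $S$ is the support of a good prefix, then $\|G(S,j)-\frac f2I\|\le\gamma\rho+3\rho^2\le0.035f$, so $G(S,j)$ is balanced.

We claim that after round $j$, on every good prefix $n$ of length $j$, the pair $(n,g)$ has joint density
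\begin{equation}\label{eq:inv}
c_j\,\phi_{G(S,j)}(g)\,h\big(A^j_S-G(S,j),g;n\big).
\end{equation}
By \eqref{eq:conv} and Lemma \ref{lem:counts}(a), this says that $n$ has its correct probability and that $g$ has conditional law $\mu_{A^j_S,G(S,j),n}$. Assume the claim for $j-1$.

In Step 1, $A-G(S,j-1)=B(S)$, and $A-G(S,j)$ differs from $B(S)$ by a matrix of rank at most $2$. So Lemma \ref{lem:change} applies with $k=4t$.

In Step 2, the displayed ratios are nonnegative by Lemma \ref{lem:haf}(a). They sum to one over $k\in\N$ by Lemma \ref{lem:counts}(b). The matrix in the numerator is supported on $\Gamma(S)$ with the vertex $j$ joined to everything. Adding $j$ to every bag gives width at most $5t$, so Lemma \ref{lem:haf}(b) computes the ratios. Values $k>t$ do not give good prefixes. After this step the joint density is
\[
c_j\,\phi_G(g)\,h\big(A^j_{S\cup\{j\}}-G\oplus0,(g,0);(n,n_j)\big).
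\]
If $n_j=0$, this is \eqref{eq:inv}. If $n_j\ge1$, then by \eqref{eq:conv} the conditional law of $g$ is the marginal of $\mu_{A,G_0,(n,n_j)}$. The draw of $g_j$ in Step 3, performed with \eqref{eq:rej}, completes it to a sample of that measure. If the new prefix is good, then $A-G_0$ and $B(S\cup\{j\})$ are both supported on $\Gamma(S)\cup\Gamma(S\cup\{j\})$ with $j$ joined to everything. Lemma \ref{lem:change} applies with $k=5t$, and the claim follows.

Thus, without a time limit, every good $n$ is output with probability at least $P_\Sigma(n)$. The expected work until the algorithm ends or draws a prefix that is not good is $2^{O(t)}\poly(m)=\poly(m/\eps)$. We set the time limit to $4/\eps$ times this bound, and treat the preprocessing in the same way. The two time limits, the failure of the preprocessing, and the vectors that are not good each contribute at most $\eps/4$ to the error.
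\end{proof}

\subsection{The case of lossy interferometers}

\begin{theorem}\label{thm:gbs}
For all $0<r_0\le r_1$ and $b\in(0,1]$ there is $\eta_*>0$ such that the following holds for every $\eta\le\eta_*$ and every $m$. Send $m$ squeezed vacua with parameters in $[r_0,r_1]$ through any lossy interferometer whose transfer matrix has squared singular values in $[b\eta,\eta]$. Then the photon counts can be sampled classically to total variation error $\eps$ in time $\poly(m/\eps)$. The same conclusion holds, with vacuum inputs allowed, for the two noise models of Example \ref{ex:noise}.
\end{theorem}

\begin{proof}
Combine Theorem \ref{thm:main} with Examples \ref{ex:loss} and \ref{ex:noise}.
\end{proof}

\begin{remark}
With $b=1$ and $r_0=r_1=r$, the theorem covers every unitary interferometer under uniform pure loss. The mean number of detected photons is then $\eta m\sinh^2r$. So $m^{3/4}$ is not the limit of polynomial-time simulation, which answers the question of \cite{Lim26a} for fully squeezed inputs.
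\end{remark}

\appendix

\section{Proof of Lemma \ref{lem:wit}}\label{app:wit}

Indices in this appendix are scalar coordinates. The constants $C,c>0$ depend only on $\gamma$ and may change from line to line. Put $\kappa=\gamma/20$. Let $L_j=3/\gamma$ for $j\in T$ and $L_j=\kappa$ for $j\notin T$. Define
\[
\psi(y)=\frac{y^6}{1+y^6},\qquad\sigma(x)=\min(|x|^{3/2},|x|^{11/6}).
\]
We first find a vector $x$ such that $T$ holds a constant fraction of the large coordinates of $Hx$. We then pass to a minimal such vector, in the manner of sublinear expanders \cite{KS94}. Finally, we show that each sparse random sample of this vector can be located from a sparser one. The last step combines Maurey's sampling argument \cite{Pis81} with the idea of containers \cite{KW82}.

\subsection{A vector with few large coordinates}

\begin{lemma}\label{lem:scale}
There is $x^\circ\in\R^N$ such that $y^\circ=Hx^\circ$ and $k^\circ=\#\{j\in T:|y^\circ_j|\ge1\}$ satisfy
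\[
k^\circ\ge1,\qquad |x^\circ_j|\le L_j|y^\circ_j|\ \text{ for all }j,\qquad\sum_j\big(\sigma(x_j^\circ)+\psi(y_j^\circ)\big)\le Ck^\circ .
\]
\end{lemma}

\begin{proof}
For $s\in[0,1]$, a unit vector $z$ supported in $T$, and $w\in\R^N$, let
\[
\Phi_s(z,w)=(z+w)^\top H(z+w)+\kappa^{-1}\|w\|^2+\tfrac65s^{1/3}\sum_j|w_j|^{5/3}-2s\|z\|_1 .
\]
This is strictly convex in $w$, and its minimizer lies in the unit ball. So $\Lambda(s)=\max_z\min_w\Phi_s(z,w)$ is continuous. We have $\Lambda(0)\ge\gamma-(\kappa^{-1}-1)^{-1}>\gamma/2$ and $\Lambda(1)\le-1$. Let $s\in(0,1)$ be the largest value with $\Lambda(s)=\gamma/2$, let $(z,w)$ attain it, and put $y=H(z+w)$.

For $s'>s$, the minimizer $w'$ of $\Phi_{s'}(z,\cdot)$ satisfies $\Phi_{s'}(z,w')<\gamma/2\le\Phi_s(z,w')$. As $s'\downarrow s$ we have $w'\to w$. Dividing by $s'-s$ and passing to the limit gives
\begin{equation}\label{eq:euler}
s^{1/3}\sum_j|w_j|^{5/3}\le5s\|z\|_1 .
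\end{equation}
Stationarity in $w$ gives $-y_j=\kappa^{-1}w_j+s^{1/3}|w_j|^{2/3}\sgn w_j$ for all $j$. By the envelope theorem, stationarity in $z$ gives $y_j=\lambda z_j+s\sgn z_j$ on $\supp z$, for a Lagrange multiplier $\lambda$. Substituting both relations and using \eqref{eq:euler},
\[
\gamma/2=\Phi_s(z,w)=\lambda+\tfrac15s^{1/3}\sum_j|w_j|^{5/3}-s\|z\|_1\le\lambda .
\]

Divide $z,w,y$ by $s$, keep the names, and put $x=z+w$. Then
\[
|y_j|=\kappa^{-1}|w_j|+|w_j|^{2/3}\ \text{ for all }j,\qquad|y_j|=1+\lambda|z_j|\ \text{ on }\supp z,\qquad\sum_j|w_j|^{5/3}\le5\|z\|_1 .
\]
Hence $|x_j|\le L_j|y_j|$ and $|w_j|\ge c\min(|y_j|,|y_j|^{3/2})$. With $M=\sum_{j\in T,\,|y_j|\ge1}|y_j|^{5/3}>0$, we obtain
\[
\sum_j|x_j|^{5/3}+\sum_j\min(|y_j|^{5/3},|y_j|^{5/2})\le CM .
\]
Now integrate over $u\in[1/2,\infty)$ against $u^{2/3}du$. The integral of $\sigma(x_j/u)$ is at most $C|x_j|^{5/3}$, because $3/2<5/3<11/6$. The integral of $\psi(y_j/u)$ is at most $C\min(|y_j|^{5/3},|y_j|^6)$. The integral of $\#\{j\in T:|y_j|\ge u\}$ is at least $cM$. So $x^\circ=x/u$ has the stated properties for some $u$.
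\end{proof}

\subsection{A minimal vector}

Fix a smooth even function $\chi:\R\to[0,1]$ that vanishes on $[-1/4,1/4]$ and equals $1$ outside $(-1/2,1/2)$. For constants $\beta,\nu\in(0,1)$ and $x\in(\beta\mathbb Z)^N$, define
\begin{gather*}
J_j(\xi,\upsilon)=\mathbf 1_{j\in T}\,\chi(\upsilon)-16\kappa^{-2}\big(|\xi|-L_j|\upsilon|\big)_+^2-\nu\psi(\upsilon),\\
J(x)=\sum_jJ_j\big(x_j,(Hx)_j\big),\qquad\sz(x)=\sum_j|x_j/\beta|^{3/2}.
\end{gather*}
Call $x\ne0$ \emph{admissible} if $J(x)\ge\nu\big(\sz(x)-\frac12\sz(x)^{11/12}\big)$.

We choose $\beta$ and $\nu$, depending only on $\gamma$, so that an admissible vector exists. Round $x^\circ$ toward zero to get $\tilde x\in(\beta\mathbb Z)^N$, and let $e=H(\tilde x-x^\circ)$. Then $\|e\|^2\le\beta^{1/6}\sum_j\sigma(x_j^\circ)\le C\beta^{1/6}k^\circ$. The first two terms of $J(\tilde x)$ add up to at least $k^\circ-4\|e\|^2-16\kappa^{-2}(3/\gamma)^2\|e\|^2$. We fix $\beta$ so that this is at least $k^\circ/2$, which also forces $\tilde x\ne0$. Since $\psi(y+e)\le64(\psi(y)+e^2)$, we have $\sz(\tilde x)+\sum_j\psi((H\tilde x)_j)\le Ck^\circ$. Hence $\tilde x$ is admissible for small $\nu$.

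From now on, $x$ is an admissible vector with minimal $\sz(x)$. Put
\begin{gather*}
y=Hx,\qquad r_j=(|x_j|-L_j|y_j|)_+,\qquad a_j=|x_j/\beta|^{3/2}+\psi(y_j),\qquad\tau=\Big\lceil\sum_ja_j\Big\rceil,\\
F=\{j\in T:\ x_j\ne0\text{ or }|y_j|>1/4\}.
\end{gather*}
We call $a(K)=\sum_{j\in K}a_j$ the weight of $K$. Since $\sz(x)\ge1$, admissibility gives
\[
\tfrac\nu2\sz(x)+16\kappa^{-2}\|r\|^2+\nu\sum_j\psi(y_j)\le\sum_{j\in T}\chi(y_j)\le\min\big(|F|,\,16\|x\|^2,\,C\tau\big).
\]
Thus $\tau\le C|F|$, $\|r\|^2\le C\tau$ and $\|r\|\le\kappa\|x\|$. It follows that $\|x_{T^c}\|\le2\kappa\|x\|$ and
\[
\|x_T\|=\|x_F\|\le(3/\gamma)\|y_F\|+\|r\|\le\big((3/\gamma)(\|H_F\|+2\kappa)+\kappa\big)\|x\| .
\]
Adding the two bounds gives $(3/\gamma)\|H_F\|\ge1-3\kappa-6\kappa/\gamma\ge1/2$. So $\|H_F\|\ge\gamma/6$. It remains to construct a procedure that finds $F$ with probability at least $e^{-C\tau}$.

Minimality enters as follows. Suppose $x=x'+x''$, where the parts are nonzero, have disjoint supports, and satisfy $\sz(x')\le\sz(x'')$. Neither part is admissible, so concavity of $s\mapsto s^{11/12}$ gives
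\begin{equation}\label{eq:split}
J(x)-J(x')-J(x'')\ge\tfrac\nu2\big(\sz(x')^{11/12}+\sz(x'')^{11/12}-\sz(x)^{11/12}\big)\ge\tfrac\nu{24}\,\sz(x')^{11/12}.
\end{equation}

We will bound the left side with the following estimates. Directly from the definition,
\begin{equation}\label{eq:crude}
|J_j(\xi,\upsilon)|\le C(\xi^2+\psi(\upsilon)),\qquad|J_j(\xi,\upsilon+e)-J_j(\xi,\upsilon)|\le C(|\xi|+|\upsilon|+|e|)|e| .
\end{equation}
There are also numbers $v_j$ with $|v_j|\le C(r_j+\min(|y_j|^5,1))$ such that, for all real $e$,
\begin{equation}\label{eq:taylor}
J_j(x_j,y_j)-J_j(x_j,y_j-e)\le v_je+Ce^2\cdot\begin{cases}1&\text{if }x_j\ne0,\\ \min(y_j^4+e^4,1)&\text{if }x_j=0.\end{cases}
\end{equation}
For $x_j=0$ this is Taylor's formula. For $x_j\ne0$, replace $|\upsilon|$ in the definition of $J_j$ by $\upsilon$ if $y_j\ge0$, and by $-\upsilon$ otherwise. This gives a lower bound for $J_j(x_j,\cdot)$ that is tight at $y_j$ and has a $C$-Lipschitz derivative. We take $v_j$ to be its derivative at $y_j$. Note that $\|v\|^2\le C\tau$.

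\subsection{Expansion}

Let $l\ge l_0$ be an integer, where $l_0$ is a sufficiently large constant. At \emph{stage} $l$ we put
\[
\theta=2^{-4l},\qquad R=\lceil2^{0.9l}\rceil,\qquad\cA_l=\{j:\ x_j\ne0\text{ or }|y_j|\ge\theta\}.
\]
Join $i$ and $j$ if $|H_{ij}|\ge\theta^{13}$, and let $\cB_k(j)$ be the ball of radius $k$ in this graph. Degrees are at most $\theta^{-26}$, so $|\cB_{3R}(j)|\le\exp(Cl2^{0.9l})$. The sets $\cA_l$ and $\cB_R(j)$ increase with $l$. For $j\in\cA_l$,
\begin{equation}\label{eq:active}
a_j\ge\theta^6/2,\qquad a_j\ge\theta^7\max(|x_j|,|v_j|).
\end{equation}
Let $\hat v$ be $v$ with its coordinates in $\cA_l$ set to zero. Call $i$ \emph{exceptional} if $|(H\hat v)_i|>\theta$. Since $\|\hat v\|^2\le C\theta^4\tau$, at most $C\theta^2\tau$ indices are exceptional. Finally, for $W\supset\cB_1(i)$ define
\[
\Psi(i,W)=\Big(\sum_{k\in\cA_l\setminus W}H_{ik}x_k\Big)^2+\Big(\sum_{k\in\cA_l\setminus W}H_{ik}v_k\Big)^2+\sum_{k\in\cA_l\setminus W}H_{ik}^2 .
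\]

\begin{lemma}\label{lem:exp}
Let $j\in\supp x$, and suppose that $\cB_R(j)$ contains no exceptional index. Then at least one of the following holds:
\begin{enumerate}[(a)]
\item $a(\cB_R(j)\cap\cA_l)>2^l$;
\item $\Psi(i,W)\ge\theta^{10}$ for some $i$ and $W$ with $\cB_1(i)\subset W\subset\cB_R(j)$;
\item $\sz(x\mathbf 1_{\cB_R(j)})>\sz(x)/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that all three fail, and write $\cB_k=\cB_k(j)$. For $0\le k\le R$, the quantity $\|x\mathbf 1_{\cB_k}\|^2$ lies between $\beta^2$ and $\beta^22^{4l/3}$. So there is $k\le R-2$ such that
\[
x'=x\mathbf 1_{\cB_k},\quad x^\partial=x\mathbf 1_{\cB_{k+2}\setminus\cB_k}\qquad\text{satisfy}\qquad\|x^\partial\|\le\omega\|x'\|,\quad\omega=C\sqrt{l/R}\le1 .
\]
Let $x''=x-x'$, $y'=Hx'$, $y''=Hx''$ and $y^\partial=Hx^\partial$. We have $\|x'\|_1\le\sz(x')\le2^l$ and $\sz(x')\le\sz(x'')$. The failure of (b) with $W=\cB_{k+2}$, and the definition of the graph, give
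\begin{equation}\label{eq:far}
|y_i''-y_i^\partial|\le\theta^5\ \text{ for }i\in\cB_{k+1},\qquad|y_i'|\le\theta^{13}2^l\le\theta\ \text{ for }i\notin\cB_{k+1}.
\end{equation}
We sum $\Delta_i=J_i(x_i,y_i)-J_i(x_i',y_i')-J_i(x_i'',y_i'')$ over three sets of indices.

\emph{Indices outside $\cA_l$.} Here $x_i=0$ and $|y_i|<\theta$. By \eqref{eq:crude} and \eqref{eq:taylor} with $e=y_i'$,
\[
\Delta_i\le v_iy_i'+C\min\big(\theta^4+(y_i')^4,1\big)(y_i')^2 .
\]
If $|y_i'|>3\theta$, then \eqref{eq:far} gives $i\in\cB_{k+1}$ and $|y_i^\partial|\ge|y_i'|-2\theta\ge|y_i'|/3$. In all cases, therefore, $\Delta_i\le v_iy_i'+C\theta^4(y_i')^2+C(y_i^\partial)^2$. The linear terms add up to $\langle H\hat v,x'\rangle$. This is at most $\theta2^l$, because $\cB_k$ has no exceptional index. The total is at most $C2^{-l}+C\omega^2\|x'\|^2$.

\emph{Indices in $\cA_l\setminus\cB_{k+1}$.} Here $x_i'=0$, so $\Delta_i\le v_iy_i'+C(y_i')^2$. We use the failure of (b) with $W=\cB_{k+1}$ at each of the at most $2^l$ indices of $\supp x'$. The linear terms add up to at most $\theta^5\|x'\|_1$. By Cauchy--Schwarz, the quadratic terms add up to at most $C\|x'\|^22^l\theta^{10}$. The total is at most $C2^{-l}$.

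\emph{Indices in $\cA_l\cap\cB_{k+1}$.} By \eqref{eq:active} there are at most $2^{l+1}\theta^{-6}$ of them. By \eqref{eq:far}, the restriction of $y''$ to this set has norm at most $\omega\|x'\|+\theta$. If $x_i''=0$, then \eqref{eq:crude} gives $\Delta_i\le C(|x_i'|+|y_i'|+|y_i''|)|y_i''|$. If $x_i''\ne0$, then $x_i=x_i^\partial$ and $|x_i|\ge\beta$, so \eqref{eq:crude} gives $\Delta_i\le C(x_i^\partial)^2$. The total is at most $C\omega\|x'\|^2+C2^{-l}$.

Since $\|x'\|^2\le\sz(x')^{4/3}\le2^{5l/12}\sz(x')^{11/12}$, we conclude that
\[
J(x)-J(x')-J(x'')\le C\big(\sqrt l\,2^{(5/12-0.45)l}+2^{-l}\big)\,\sz(x')^{11/12}.
\]
For large $l_0$ this contradicts \eqref{eq:split}.
\end{proof}

Let $l_1$ be the least $l\ge l_0$ with $2^l\ge\tau$. At stage $l_1$ no index is exceptional and (a) is impossible. So is (b), because \eqref{eq:active} gives $\Psi\le3\theta^{26}(\theta^{-7}2^{l_1})^2<\theta^{10}$. Hence every $j\in\supp x$ satisfies (c) at stage $l_1$.

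Let $i_*\in\supp x$ satisfy (c) at the first stage at which some index of $\supp x$ does. It then satisfies (c) at all later stages. Two balls that satisfy (c) intersect. Thus, at every stage, (c) for $j\in\supp x$ implies $j\in\cB_{2R}(i_*)$. At stage $l_1$, every $j\in\cA_{l_1}\setminus\supp x$ has a neighbor in $\supp x$, since otherwise $|y_j|\le\theta^{13}\|x\|_1<\theta$. Therefore
\begin{equation}\label{eq:top}
F\subset\cA_{l_0}\subset\cA_{l_1}\subset\cB_{3R}(i_*)\qquad\text{at stage }l_1 .
\end{equation}

\subsection{Random containers}

Fix a stage $l<l_1$ and $u\in\{x,v\}$. A \emph{trial} consists of independent Poisson variables $p_k^\pm$ with means $2^{-l}(a_k\pm\theta^7u_k)/2$ for $k\in\cA_l$, and $p_k^\pm=0$ for the other $k$. The means are nonnegative by \eqref{eq:active}. The \emph{container} of the trial is
\begin{equation}\label{eq:cont}
\supp(p^++p^-)\cup\{i:|\xi_i|\ge\theta^5/2\},\qquad\text{where }\xi=2^l\theta^{-7}H(p^+-p^-).
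\end{equation}
We run $l^2$ trials for each choice of $u$, with all trials at all stages independent. Let $\cC_l$ consist of $i_*$ and the containers of stage $l$, and let $\cC_{l_1}=\{i_*\}$. Put $\cN_l=\bigcup_{i\in\cC_l}\cB_{3R}(i)$ and $\lambda_l=2^{0.95l}$.

\begin{lemma}\label{lem:cover}
For $l_0\le l\le l_1$, we have $\E|\cN_l|\le e^{\lambda_l/2}\tau$ and $\E\,a(\cA_l\setminus\cN_l)\le2\cdot4^{-l}\tau$.
\end{lemma}

\begin{proof}
For $l=l_1$ use \eqref{eq:top} and the bound on the size of balls. Let $l<l_1$. In a trial, $\E\xi=H(u\mathbf 1_{\cA_l})$ and $\E\|\xi-\E\xi\|^2\le2^l\theta^{-14}\tau$. At most $C\theta^{-30}\tau$ coordinates of $\E\xi$ have modulus at least $\theta^5/4$. For $u=x$ this follows from $\sum_j\psi(y_j)\le\tau$, and for $u=v$ from $\|v\|^2\le C\tau$. Hence $\E|\cC_l|\le2^{Cl}\tau$, and the first claim follows from the bound on the size of balls.

A trial's container meets any given subset of $\cA_l$ of weight more than $2^l$ with probability at least $1-1/e$. We claim that it also meets $W$ with probability at least $c$ whenever $\Psi(i,W)\ge\theta^{10}$, for one of the two choices of $u$. Let $X$ be the contribution to $\xi_i$ of the indices outside $W$. Its mean is $\sum_{k\in\cA_l\setminus W}H_{ik}u_k$. By \eqref{eq:active}, its variance is at least $\sum_{k\in\cA_l\setminus W}H_{ik}^2$. So $\E X^2\ge\theta^{10}/2$ for one choice of $u$. The variable $X$ is compound Poisson, with jumps of modulus at most $2^l\theta^{6}\le(\E X^2)^{1/2}$. Its cumulant of order $q\le4$ is thus at most $(\E X^2)^{q/2}$ in modulus, so $\E X^4\le15(\E X^2)^2$. The Paley--Zygmund inequality gives $\P(|X|\ge\theta^5/2)\ge c$. On this event, either $p^++p^-$ is nonzero somewhere in $W$, or $\xi_i=X$. In both cases the container meets $W$.

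Call $j\in\cA_l$ \emph{spoiled} if $\cB_{R+1}(j)$ contains an exceptional index and $a(\cB_{2R+2}(j)\cap\cA_l)\le2^l$. The spoiled indices within distance $R+1$ of a given exceptional index lie within distance $2R+2$ of each other, so they have weight at most $2^l$. All spoiled indices together have weight at most $C\theta^22^l\tau\le4^{-l}\tau$.

Let $j\in\cA_l$ be unspoiled. There are three cases.
\begin{itemize}
\item The set $\cB_{2R+2}(j)\cap\cA_l$ has weight more than $2^l$.
\item The ball $\cB_1(j)$ misses $\supp x$. Then $\Psi(j,\cB_1(j))\ge y_j^2\ge\theta^{10}$.
\item Some $j'\in\cB_1(j)\cap\supp x$ satisfies the hypothesis of Lemma \ref{lem:exp}. Then either (a) or (b) holds for $j'$, or $j\in\cB_{2R+1}(i_*)$.
\end{itemize}
In every case, $\P(j\notin\cN_l)\le(1-c)^{l^2}\le4^{-l}$. This proves the second claim.
\end{proof}

\subsection{The guessing procedure}

For $l_0-1\le l<l_1$, let $\pi_l(j)=\sum_{l'=l+1}^{l_1}e^{-\lambda_{l'}}\mathbf 1\{j\in\cN_{l'}\}$, which is at most $1/2$. The procedure $\mathsf{Guess}(H,i)$ works as follows.
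\begin{enumerate}
\item Guess $\tau$, giving the value $k\ge1$ probability $2^{-k}$. This determines $l_1$.
\item Guess $i_*$ uniformly in the ball $\cB_{3R}(i)$ of stage $l_1$.
\item For $l=l_1-1,\dots,l_0$, guess the $2l^2$ pairs $(p^+,p^-)$ of stage $l$. The entries are independent, and entry $j$ equals $k\in\N$ with probability $(1-\pi_l(j))\pi_l(j)^k$. Compute $\cN_l$ from \eqref{eq:cont}.
\item Output a set that contains each $j$ independently with probability $\pi_{l_0-1}(j)$.
\end{enumerate}
It uses only $H$, $i$ and the constant $l_0$, and it runs in expected polynomial time.

Let $i\in F$. By \eqref{eq:top}, the first two guesses are correct with probability at least $2^{-\tau}\exp(-Cl_12^{0.9l_1})\ge e^{-C\tau}$. Fix an outcome of the trials of the previous subsection, and let $P_l(j)$ be the sum of all the $p_j^\pm$ at stage $l$. The procedure then reproduces this outcome and outputs $F$ with probability at least $e^{-Q}$, where
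\[
Q=\sum_{l=l_0}^{l_1-1}\sum_j\Big(P_l(j)\log\frac1{\pi_l(j)}+8l^2\pi_l(j)\Big)+\sum_{j\in F}\log\frac1{\pi_{l_0-1}(j)}+2\sum_j\pi_{l_0-1}(j).
\]
We bound the mean of $Q$ over the trials. Lemma \ref{lem:cover} gives $\E\sum_j\pi_l(j)\le C2^{-l}\tau$. Every $j\in\cA_{l+1}$ lies in $\cN_{l_1}$, so
\[
\log\frac1{\pi_l(j)}\le\lambda_{l+1}+\sum_{l'=l+1}^{l_1-1}\lambda_{l'+1}\mathbf 1\{j\notin\cN_{l'}\}.
\]
Lemma \ref{lem:cover} then gives $\E\sum_{j\in\cA_{l+1}}a_j\log(1/\pi_l(j))\le C\lambda_l\tau$. The variable $P_l(j)$ is independent of $\pi_l$, vanishes outside $\cA_l$, and has mean $2l^22^{-l}a_j$ on $\cA_l$. Also $a_j\ge\psi(1/4)$ on $F$. Therefore
\[
\E Q\le C\tau+C\tau\sum_{l\ge l_0}l^22^{-l}\lambda_l\le C\tau .
\]
Some outcome has $Q\le C\tau$. Hence $\P(\mathsf{Guess}(H,i)=F)\ge e^{-C\tau}\ge c^{|F|}$. \qed

\section{Proof of Theorem \ref{thm:dec}}\label{app:dec}

Indices are again modes. A family of subsets of $[m]$ is \emph{thin} if each index belongs to at most $C^k$ members of size $k$, where $C$ depends only on $\gamma$. Put $\gamma_0=\gamma/6$.

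\subsection{Witnesses of small diameter}

\begin{lemma}\label{lem:fam}
There is a thin family $\cF$ with the following property. If $\gamma_1\in\{\gamma_0,\gamma_0/24\}$ and $X,Y$ are disjoint sets with $\|E_{XY}\|\ge\gamma_1$, then some $F\in\cF$ satisfies $F\subset X\cup Y$ and $\|E_{F\cap X,F\cap Y}\|\ge\gamma_1/6$. With probability at least $1-\eps$, the members of size at most $t$ of such a family can be listed in expected time $\poly(m,2^t,\log(1/\eps))$.
\end{lemma}

\begin{proof}
Treat the two values of $\gamma_1$ separately and take the union. Let $H=\big(\begin{smallmatrix}0&E\\E&0\end{smallmatrix}\big)$, so that each mode owns four coordinates. Given a mode $v$, run $\mathsf{Guess}$ from a random one of its coordinates and return the modes that own the output. Apply Lemma \ref{lem:wit} to the set $T$ formed by the coordinates of $X$ in the first copy and those of $Y$ in the second. It yields a set $F$ of modes with the required norm, which is returned with probability at least $C^{-|F|}$ from every $v\in F$. The family $\cF^\circ$ of all sets with this last property is thin.

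Run the procedure $O(C^t\log(mtC^t/\eps))$ times from each mode. List the sets $F$ with $|F|\le t$ whose empirical frequency is at least $C^{-|F|}/2$ from every $v\in F$. This list is thin. By the Chernoff bound, with probability at least $1-\eps/2$ it contains all members of $\cF^\circ$ of size at most $t$. We take its union with $\cF^\circ$.
\end{proof}

For an integer $s\ge2$ let $p=\lceil\log_2(2s)\rceil$, and join $u$ and $v$ if $\|E_{uv}\|\ge\gamma_0/(48s)$. Let $\mathbb B_s(v)$ be the ball of radius $2p$ in this graph. Since $\sum_v\|E_{uv}\|^2\le2$, its size is at most
\[
V(s)=\big(1+2(48s/\gamma_0)^2\big)^{2p}=\exp\big(O(\log^2s)\big).
\]
Let $\cW_s$ consist of the $F\in\cF$ with $|F|\le s$ and $F\subset\mathbb B_s(v)$ for all $v\in F$. These families increase with $s$. For $U\subset[m]$, let $\cP_s(U)$ be the partition of $U$ into connected components of the hypergraph $\{F\in\cW_s:F\subset U\}$.

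\begin{lemma}\label{lem:cut}
If $U$ contains no member of $\cF$ of size more than $s$, then the part of $E_U$ outside the diagonal blocks of $\cP_s(U)$ has norm at most $2\gamma_0$.
\end{lemma}

\begin{proof}
Assign each block to $X$ or $Y$ by a fair coin. The off-block part is twice the mean of $\big(\begin{smallmatrix}0&E_{XY}\\E_{YX}&0\end{smallmatrix}\big)$. So it suffices to show that $\|E_{XY}\|<\gamma_0$ for every assignment.

Suppose not, and put $\gamma'=\gamma_0/6$. Lemma \ref{lem:fam} gives $F\subset U$ such that $|F|\le s$ and the restriction $M$ of the above matrix to $F$ has norm at least $\gamma'$. Obtain $M'$ by erasing the $2\times2$ blocks of $M$ of norm less than $\gamma'/(8s)$. Then $\|M-M'\|\le\gamma'/8$. Since $\operatorname{tr}(M')^{2p}\ge(7\gamma'/8)^{2p}$, some coordinate vector $e$ satisfies $\|(M')^pe\|^2\ge(7\gamma'/8)^{2p}/(2s)$. Let $F'$ be the set of modes within $p$ steps of the mode of $e$ in the graph of $M'$. Then $(M')^pe=(M'_{F'})^pe$, and hence
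\[
\|M_{F'}\|\ge\frac{7\gamma'}{8\sqrt2}-\frac{\gamma'}8\ge\frac{\gamma'}4=\frac{\gamma_0}{24}.
\]
A second use of Lemma \ref{lem:fam} gives a member of $\cF$ inside $F'$ that meets both $X$ and $Y$. It belongs to $\cW_s$, which contradicts the definition of $\cP_s(U)$.
\end{proof}

\subsection{The family $\cK$}

Put $t_0=t$ and $t_a=\lceil\log_2V(t_{a-1})\rceil$ for $a=1,2$. Then $t_1=O(\log^2t)$ and $t_2=O((\log\log t)^2)$. We choose $t_{\min}$ so that $t_2\le t_1\le t_0$ and $V(t_2)^{2t_2}\le t$ for all $t\ge t_{\min}$.

A \emph{chain} is the union of a sequence of members of $\cF$ in which consecutive sets intersect and nonconsecutive sets are disjoint. Chains form a thin family. Indeed, the number of such sequences that have total size $k$ and start with a set containing a given index is at most $\sum\prod_ik_iC^{k_i}\le(4C)^k$, the sum being over compositions of $k$. A chain of size $k$ containing that index is a union of two such sequences, each of total size at most $2k$. The same count shows that the chains of size at most $t$ can be listed in time $\poly(m,2^t)$.

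For $a\in\{1,2\}$, an \emph{$a$-piece} is a set of size more than $t_a$ that is a chain or a union of two intersecting chains. Pieces also form a thin family, say with constant $C_1$. An \emph{$a$-tree} is a finite rooted tree of $a$-pieces in which every child meets $\mathbb B_{t_{a-1}}(u)$ for some $u$ in its parent. We let $\cK$ consist of:
\begin{enumerate}[(i)]
\item all chains;
\item for each $v$, all nonempty sets of indices reachable from $v$ by at most $2t_2$ moves from an index $u$ to an index of $\mathbb B_{t_2}(u)$;
\item for $a=1,2$, the unions of those $a$-trees in which no index belongs to more than two pieces.
\end{enumerate}

There are at most $mC^k$ sets of size $k$ in (i), and at most $m2^t$ sets in (ii). To count (iii), give a tree the weight $\lambda^{k}$, where $k$ is the sum of the sizes of its pieces and $\lambda=1/(2e^2C_1)$. We claim that the $a$-trees whose root contains a given index have total weight at most $2^{-t_a}$. Use induction on the depth. A root of size $k$ offers at most $kV(t_{a-1})\le k2^{t_a}$ indices at which a list of subtrees can be attached. The total weight is therefore at most
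\[
\sum_{k>t_a}(C_1\lambda)^k(1-2^{-t_a})^{-k2^{t_a}}\le\sum_{k>t_a}(e^2C_1\lambda)^k=2^{-t_a}.
\]
A set of size $k$ in (iii) comes from a tree of weight at least $\lambda^{2k}$. There are thus at most $2m\lambda^{-2k}$ such sets. This proves the stated bound on $\cK$ for a suitable $D$.

\subsection{The graphs and their tree decompositions}

Insert the elements of $S$ in increasing order. For each $a\in\{1,2\}$, maintain a family of disjoint chains, called \emph{$a$-cores}, which are contained in the current set and have sizes in $(t_a,t]$. After each insertion, add the first available chain in a fixed order, if there is one. A new core must contain the inserted element, so the family stays maximal. Let $Z_a$ be the union of the $a$-cores, and put
\[
U_0=S,\qquad U_1=S\setminus Z_1,\qquad U_2=U_1\setminus Z_2,\qquad U_3=\emptyset .
\]
The graph $\Gamma(S)$ joins $u$ and $v$ if, for some $a\in\{0,1,2\}$, they lie in the same block of $\cP_{t_a}(U_a)$ and at least one of them is outside $U_{a+1}$.

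Now let $n$ be good. By (i), $\supp n$ contains no chain of size more than $t$. So for $S=S_j$, the set $U_a$ contains no chain of size more than $t_a$, for $a=0,1,2$.

\begin{proof}[Proof of (a)]
Let $M_a$ be the off-block part of $E_{U_a}$ for the partition $\cP_{t_a}(U_a)$. Lemma \ref{lem:cut} gives $\|M_a\|\le2\gamma_0$. The three partitions are nested. A pair of distinct indices is a non-edge exactly when, for some $a$, it lies in $U_a$, is separated at level $a$, and is not separated at an earlier level. Thus $E_S-E\circ\Gamma(S)=M_0+\tilde M_1+\tilde M_2$, where $\tilde M_a$ is the block-diagonal part of $M_a$ for the partition of level $a-1$. Its norm is at most $6\gamma_0=\gamma$.
\end{proof}

For (b) we need one more estimate.

\begin{lemma}\label{lem:core}
Let $a\in\{1,2\}$, let $U\subset\supp n$, and let $P$ be a block of $\cP_{t_{a-1}}(U)$. If $Z_a$ is the union of the $a$-cores of some $S_j$, then $n(Z_a\cap P)\le t$.
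\end{lemma}

\begin{proof}
Let $Q_1,\dots,Q_k$ be the $a$-cores that meet $P$. We build an $a$-tree that covers them. Its root is $Q_1$, and $W_1$ is a single element of $Q_1\cap P$.

Let $i\ge2$. If $Q_i$ meets $W_{i-1}$, put $R_i=\emptyset$. Otherwise, take a shortest sequence $F_1,\dots,F_q$ of members of $\cW_{t_{a-1}}$ inside $P$ such that $F_1$ meets $W_{i-1}$, consecutive sets intersect, and $F_q$ meets $Q_i$. Put $R_i=F_2\cup\dots\cup F_q$. By minimality, $R_i$ is empty or a chain, and it is disjoint from $W_{i-1}$. In both cases, set $W_i=W_{i-1}\cup R_i$.

The set $R_i\cup Q_i$ is an $a$-piece. It meets $\mathbb B_{t_{a-1}}(u)$ for some $u\in W_{i-1}$, and we attach it to an earlier piece containing $u$. The sets $R_i$ are pairwise disjoint, and so are the $Q_i$. Hence no index lies in more than two pieces. The union of the tree belongs to $\cK$ and is contained in $\supp n$, so it carries at most $t$ photons.
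\end{proof}

\begin{proof}[Proof of (b)]
Let $Z_1,Z_2$ refer to $S_j$. They contain the corresponding sets for $S_{j-1}$. Let $U_a^*$ be the union of the sets $U_a$ for $S_{j-1}$ and for $S_j$, and put $\cP^a=\cP_{t_a}(U_a^*)$. These partitions are nested.

Any new core contains $j$. So the set $U_2$ either gains only $j$ or gains nothing, and in the first case it loses nothing. Hence $U_2^*$ is one of the two sets $U_2$, and it contains no chain of size more than $t_2$. Two indices of a block $P_2\in\cP^2$ are joined by a shortest sequence of members of $\cW_{t_2}$. Its union is a chain, so the sequence has at most $2t_2$ terms. Thus $P_2$ is of type (ii), and $n(P_2)\le t$.

Form a forest whose nodes are the blocks of $\cP^0$, $\cP^1$ and $\cP^2$, each placed below the block of the previous level that contains it. For $P_2\subset P_1\subset P_0$, give these three nodes the bags
\[
Z_1\cap P_0,\qquad(Z_1\cap P_0)\cup(Z_2\cap P_1),\qquad(Z_1\cap P_0)\cup(Z_2\cap P_1)\cup P_2 .
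\]
Join the roots to a common node with an empty bag. An index in $Z_1$ appears in all nodes of the subtree of its block $P_0$. An index in $Z_2\setminus Z_1$ lies in $U_1^*$ and appears in all nodes of the subtree of its block $P_1$. Any other index lies in $U_2^*$ and appears only in the node of its block $P_2$. So the nodes containing a given index form a nonempty subtree.

Every edge of $\Gamma(S_{j-1})\cup\Gamma(S_j)$ lies inside some $P_0$ with an end in $Z_1$, or inside some $P_1$ with an end in $Z_2$, or inside some $P_2$. In each case both ends share a bag. We have therefore built a tree decomposition. By Lemma \ref{lem:core}, its $n$-width is at most $3t\le4t$. All steps use only the lists of members of $\cF$ and of chains of size at most $t$, so they take time $\poly(m,D^t)$.
\end{proof}

\end{document}
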